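\documentclass[a4paper,11pt]{amsart}
\usepackage{amssymb,amsmath,amsthm}
\newtheorem{thm}{Theorem}
\newtheorem*{maina}{Theorem A}
\newtheorem*{mainb}{Theorem B}
\newtheorem{corollary}[thm]{Corollary}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{question}[thm]{Question}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}
\newcommand{\En}{\mathcal E}
\numberwithin{equation}{section}

\title[Fisher zeros of the Ising model]{Location of Fisher zeros for the Ising model on graphs of large bounded degree}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
On graphs of maximum degree $\Delta$, the zero-field Ising partition function is known to be zero-free and efficiently approximable in a disk of complex inverse temperatures $\beta$ of radius about $1/\Delta$. For non-real $\beta$, hardness is known from radius about $1/\sqrt\Delta$ onwards. We close this gap up to logarithmic factors. The tractable region is not a disk but a thin rectangle, of width $\Delta^{-1+o(1)}$ in the real direction and height $\Delta^{-1/2+o(1)}$ in the imaginary direction. In particular, the threshold angle for approximating amplitudes of the corresponding commuting quantum circuits is $\Delta^{-1/2+o(1)}$. The proof writes the partition function as an average of Gaussian integrals and controls this average with the Schwarz lemma.
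\end{abstract}

\maketitle

\section{Introduction and main result}
The \emph{zero-field Ising partition function} of a simple graph $G=(V,E)$ at inverse temperature $\beta\in\mathbb C$ is
\[
Z_G(\beta):=2^{-|V|}\sum_{\sigma\in\{-1,1\}^V}\exp\Big(\beta\sum_{uv\in E}\sigma_u\sigma_v\Big).
\]
Up to a nonzero factor this is the polynomial $\sum_{U\subseteq V}b^{|\delta(U)|}$ in $b=e^{-2\beta}$, where $\delta(U)$ is the edge cut determined by $U$. Its zeros are called \emph{Fisher zeros}. We write $\mathcal G_\Delta$ for the class of simple graphs of maximum degree at most $\Delta$.

At real temperature and complex external field, the ferromagnetic model on $\mathcal G_\Delta$ is well understood. Peters and Regts \cite{PR20} located its zeros, and Buys, Galanis, Patel and Regts \cite{BGPR} showed that they mark the transition from easy to hard approximation.

At complex temperature even the scale of the transition has been open. Zero-free regions were found by Barvinok \cite{Ba}, Mann and Bremner \cite{MB}, Liu, Sinclair and Srivastava \cite{LSS}, Barvinok and Barvinok \cite{BB}, and Galanis, Goldberg and Herrera-Poyatos \cite{GGH}. Patel, Regts and Stam \cite{PRS} obtained the disk $|\tanh\beta|\le(1-o(1))/(\Delta-1)$, which is asymptotically the best possible disk. All these regions have diameter $O(1/\Delta)$. In the other direction, the following is proved in \cite{GGH}.
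\begin{itemize}
\item[(H)] Let $\Delta\ge3$, and let $b=e^{-2\beta}\notin\mathbb R\cup\{i,-i\}$ be algebraic with $|\tanh\beta|>1/\sqrt{\Delta-1}$. Then it is \#P-hard to approximate $|Z_G(\beta)|$ within a factor $1.01$ on $\mathcal G_\Delta$.
\end{itemize}

We show that each of the two scales is correct in one direction.

\begin{maina}[zero-free region]
Let $\Delta$ be sufficiently large. Then $Z_G(\beta)\ne0$ for every $G\in\mathcal G_\Delta$ whenever
\begin{equation}\label{eq:rect}
|\Re\beta|<\frac1{\Delta\log^{27}\Delta}\qquad\text{and}\qquad|\Im\beta|<\frac1{\sqrt\Delta\,\log^{27}\Delta}.
\end{equation}
\end{maina}

\begin{mainb}[optimality]
Let $\Delta$ be sufficiently large.
\begin{itemize}
\item[(i)] There are $G\in\mathcal G_\Delta$ and a zero $\beta$ of $Z_G$ with $|\Re\beta|\le\Delta^{-4/3}$ and $|\Im\beta|\le2\sqrt{(\log\Delta)/\Delta}$.
\item[(ii)] Let $|\Im\beta|<\pi/2$ and let $e^{-2\beta}\notin\mathbb R\cup\{i,-i\}$ be algebraic. If $|\Re\beta|\ge20(\log\Delta)/\Delta$ or $|\Im\beta|\ge2/\sqrt\Delta$, then it is \#P-hard to approximate $|Z_G(\beta)|$ within a factor $1.01$ on $\mathcal G_\Delta$.
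\end{itemize}
\end{mainb}

Theorem A is the main result, while Theorem B follows from two simple constructions and (H). We have not optimized the exponent $27$. The couplings may also vary from edge to edge, see Theorem~\ref{thm:multi}.

For random regular graphs, Bencs, Huang, Lee, Liu and Regts \cite{BHLLR} recently proved zero-freeness near the negative real axis up to the scale $1/\sqrt\Delta$. Theorem A makes no assumption of randomness, girth or expansion.

\subsection{Motivation}
Suppose that a simply connected domain in the $b$-plane contains $1$ and is zero-free for all $G\in\mathcal G_\Delta$. Then Barvinok's interpolation method \cite{Ba}, with the algorithm of Patel and Regts \cite{PaR}, gives a deterministic approximation scheme at each of its points (cf.\ \cite{LSS}). Hence Theorem A has the following consequence.

\begin{corollary}
Let $\Delta$ be sufficiently large, and let $\beta$ satisfy \eqref{eq:rect} with $e^{-2\beta}$ algebraic. Given $G\in\mathcal G_\Delta$ and $\varepsilon>0$, one can compute $Z_G(\beta)$ with relative error $\varepsilon$ in deterministic time polynomial in $|V|/\varepsilon$.
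\end{corollary}

The imaginary axis is of particular interest. For real $t$ and Pauli operators $X_v$ we have
\[
Z_G(it)=\Big\langle0\cdots0\Big|\exp\Big(it\sum_{uv\in E}X_uX_v\Big)\Big|0\cdots0\Big\rangle .
\]
This is an amplitude of a commuting (IQP) quantum circuit, which was the motivation in \cite{MB}. By the corollary and (H), approximating it turns from easy to \#P-hard at $t=\Delta^{-1/2+o(1)}$.

Our method does not remove the logarithms. On the real axis the zero-free interval reaches $|\tanh\beta|=1/(\Delta-1)$ by \cite{LSS}, which suggests the following.

\begin{question}
Can the first bound in \eqref{eq:rect} be replaced by $(1-o(1))/\Delta$? Is a logarithmic factor needed in the second?
\end{question}

\subsection{Approach}
The standard methods stop at the scale $1/\Delta$. Arguments that allow arbitrary boundary conditions, such as the tree recursion in \cite{PR20}, fail because a vertex with $\Delta$ fixed neighbors contributes $\cosh(\Delta\beta)$, which vanishes at $\beta=i\pi/(2\Delta)$. Expansions estimated in absolute value cannot tell $\beta$ from $|\beta|$.

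For Gaussian spins there is no difficulty, since an integral $\int e^{-x^TUx/2}dx$ with $\Re U$ positive definite never vanishes, whatever $\Im U$ is. We therefore replace the spins by Gaussians one at a time, as in Lindeberg's proof of the central limit theorem, and keep all correction terms. A spin in an imaginary field $iy$ contributes $\cos y$, which returns to $\pm1$ on $\pi\mathbb Z$, and in a dense part of the graph many spins can be at such a resonance together. To handle this we center each Gaussian at a value of $y$ predicted from the earlier corrections.

The result is a gas of polymers, in the sense of \cite{KP}, with an additional long-range interaction given by a determinant. We treat this interaction by extending it holomorphically and applying the Schwarz lemma.

The separation into small and large fields is a standard idea in constructive field theory. Spin systems were written as averages of determinants by Brydges, Fr\"ohlich and Spencer \cite{BFS}. Resolvent bounds that are uniform in the imaginary part also underlie Rivasseau's loop vertex expansion \cite{Ri}.

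\subsubsection{Organization}
Section~\ref{sec:crit} gives a criterion for an average of holomorphic functions to be nonzero. Section~\ref{sec:gauss} derives the polymer representation. We combine the two in Section~\ref{sec:free} to prove Theorem A. Theorem B is proved in Section~\ref{sec:hard}.

\section{A criterion for non-vanishing}\label{sec:crit}
Let $\mathbb D$ be the open unit disk. For $j=1,\dots,q$ let $\mathcal L_j$ be a measurable space of \emph{labels}, with a complex measure $\mu_j$ and measurable functions $r:\mathcal L_j\to(0,1)$ and $M:\mathcal L_j\to(0,\infty)$.

Call a measurable function $f$ on $\mathcal L_j\times\mathbb D$ \emph{admissible} if each $f(L,\cdot)$ is holomorphic and $f(L,0)$ does not depend on $L$. We denote this common value by $f(0)$ and put
\[
I_jf:=f(0)+\int f(L,r(L))\,d\mu_j(L).
\]

\begin{lemma}\label{lem:crit}
Let $\Phi(\omega_1,\dots,\omega_q)$ be a measurable function on $\prod_j(\mathcal L_j\times\mathbb D)$ that is admissible in each variable, with $\Phi(0,\dots,0)\neq0$. Suppose that for each $j$, each $L\in\mathcal L_j$ and all values of the other variables,
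\begin{equation}\label{eq:ratio}
\big|\Phi|_{\omega_j=(L,r(L))}\big|\le M(L)\,\big|\Phi|_{\omega_j=0}\big|,
\end{equation}
and that for each $j$,
\begin{equation}\label{eq:small}
\int\frac{M(L)}{1-r(L)}\,d|\mu_j|(L)\le\frac14.
\end{equation}
Then $I_q\cdots I_1\Phi\ne0$.
\end{lemma}

\begin{proof}
Let $\varphi,\psi$ be admissible on $\mathcal L_1\times\mathbb D$. Assume that $|\varphi(L,r(L))|\le M(L)|\varphi(0)|$ for all $L$, and that $|\psi|\le|\varphi|$ everywhere. We claim that
\begin{equation}\label{eq:claim}
|I_1\varphi|\ge\tfrac34|\varphi(0)|\qquad\text{and}\qquad|I_1\psi|\le|I_1\varphi|.
\end{equation}
The first inequality follows from \eqref{eq:small}. If $\varphi(0)=0$, both sides of the second vanish. Otherwise $f=\psi/\varphi$ extends holomorphically to each disk $\{L\}\times\mathbb D$, with $|f|\le1$. The Schwarz--Pick lemma gives
\[
|f(L,r)-f(0)|\le\frac{1-|f(0)|^2}{1-r}\le\frac{2(1-|f(0)|)}{1-r}.
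\]
Since $I_1\psi=f(0)I_1\varphi+\int(f(L,r(L))-f(0))\varphi(L,r(L))\,d\mu_1$, we obtain
\[
|I_1\psi|\le|f(0)|\,|I_1\varphi|+\tfrac12(1-|f(0)|)\,|\varphi(0)|\le|I_1\varphi|.
\]
This proves the claim.

Now consider $I_1\Phi$. It is admissible in the remaining variables by \eqref{eq:ratio} and dominated convergence, and it is nonzero at the origin by \eqref{eq:claim}. For $j\ge2$, apply \eqref{eq:claim} to $\varphi=M(L)\Phi|_{\omega_j=0}$ and $\psi=\Phi|_{\omega_j=(L,r(L))}$, viewed as functions of $\omega_1$. This shows that $I_1\Phi$ satisfies \eqref{eq:ratio} with the same $M$. The lemma follows by induction on $q$.
\end{proof}

\section{Gaussian representation}\label{sec:gauss}
For a complex symmetric $n\times n$ matrix $J$ put
\[
Z(J):=2^{-n}\sum_{\sigma\in\{-1,1\}^n}e^{\sigma^TJ\sigma/2}.
\]
We use $\|\cdot\|$ for the Euclidean norm and the corresponding operator norm. Theorem A is the case of the next theorem in which $J$ is $\beta$ times the adjacency matrix.

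\begin{thm}\label{thm:multi}
Let $\Delta$ be sufficiently large and let $G\in\mathcal G_\Delta$ have vertex set $V=\{1,\dots,n\}$. Let $J=P+iQ$, where $P,Q$ are real symmetric matrices supported on the edges of $G$. If $\|P\|\le\log^{-27}\Delta$ and every row of $Q$ has norm at most $\log^{-27}\Delta$, then $Z(J)\ne0$.
\end{thm}

We fix such $G$ and $J$ in this section and the next, and set
\[
\ell=\log\Delta,\qquad w=\ell^{13},\qquad\delta_1=\ell/w,\qquad\delta_2=\ell^3/w.
\]
Thus $\|P\|$ and the row norms of $Q$ are at most $1/(\ell w^2)$. The letter $C$ denotes absolute constants, and all estimates assume that $\Delta$ exceeds an absolute constant.

\subsection{Two identities}
For $u>0$ and $y\in\mathbb R$ consider the complex measure
\[
\gamma_{u,y}(dx):=\sqrt{u/2\pi}\;e^{-ux^2/2-iyx}\,dx
\]
on $\mathbb R$. For $c,t\in\mathbb R$ put
\[
\rho_c(t):=\frac w{\sqrt{2\pi}}\left(e^{1/(2w^2)}\cos(c+t)-\frac{\cos c}{\sqrt{1-w^{-2}}}\exp\Big(\frac{-t^2}{2(1-w^{-2})}\Big)\right).
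\]
Then $|\rho_c|\le Cw$ and $\rho_{-c}(-t)=\rho_c(t)$, and $\rho_c=(\cos c)\rho_0$ if $c\in\pi\mathbb Z$. Expanding $\cos(c+t)$ and using Taylor's theorem gives
\begin{equation}\label{eq:rho}
|\rho_c(t)|\le Cw\big(|t\sin c|+t^4+w^{-4}\big)\qquad\text{for }|t|\le1.
\end{equation}

\begin{lemma}\label{lem:spin}
If $f(x)e^{-x^2/(2w^2)}$ is a Schwartz function, then for every $c\in\mathbb R$,
\[
\frac{f(1)+f(-1)}2=\cos c\int f\,d\gamma_{1,c}+\int_{\mathbb R}\rho_c(t)\Big(\int f\,d\gamma_{w^{-2},c+t}\Big)dt.
\]
\end{lemma}

\begin{proof}
Let $g$ be the density of $\gamma_{w^{-2},0}$ and let $\nu$ be the uniform measure on $\{-1,1\}$. The measure $\nu'=(\nu-\cos c\,\gamma_{1,c})/g$ is finite, and $\int e^{i(c+t)x}d\nu'(x)=2\pi\rho_c(t)$. Apply Fourier inversion to $fg$ in the integral $\int fg\,d\nu'$.
\end{proof}

\begin{lemma}\label{lem:cosh}
Let $a>0$ and $0<\theta\le1$. There is a complex measure $\lambda$ on the circle $|s-a|=(1+\theta)a$, of total variation at most $2e^{1/(2a)}/\theta$, such that
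\[
\cosh z=\int e^{sz^2/2}\,d\lambda(s)\qquad\text{for all }z\in\mathbb C.
\]
Moreover, if $|s-a|<(1+2\theta)a$, then
\begin{equation}\label{eq:sz}
\Re(sz^2)\le2a(\Re z)^2+2\theta a|z|^2.
\end{equation}
\end{lemma}

\begin{proof}
Let $\xi$ be a standard normal variable. Then
\[
e^{-az^2/2}\cosh z=e^{1/(2a)}\,\mathbb E\big[\cos(\xi/\sqrt a)\cos(\sqrt a\,\xi z)\big]=\sum_{k\ge0}d_k\frac{(z^2/2)^k}{k!},
\]
where $|d_k|\le e^{1/(2a)}a^k$ because $\mathbb E\xi^{2k}=(2k)!/(2^kk!)$. Let $\lambda$ have density $\sum_kd_k(s-a)^{-k}$ with respect to the uniform probability measure on the circle. Then $\int(s-a)^kd\lambda=d_k$, which gives the first statement. The second follows from $\Re(sz^2)\le a\Re(z^2)+|s-a||z|^2$.
\end{proof}

\subsection{Replacing the spins}
Consider the positive definite matrix
\[
\Gamma:=w^{-2}I+w^2Q^2.
\]
We have $\Gamma_{vv}\le2w^{-2}$, and $\Gamma_{uv}=0$ if $u$ and $v$ are at distance greater than $2$.

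We apply Lemma~\ref{lem:spin} to the spins $v=1,\dots,n$ in turn. In each resulting term the spin at $v$ is replaced by a measure $\gamma_{u_v,y_v}$, and $v$ is declared \emph{plain}, \emph{near} or \emph{far}. The center $c=c_v$ depends on the earlier choices, as follows.

Let $F$ be the set of far vertices smaller than $v$, and define the \emph{prediction}
\[
m_v:=\Gamma_{vF}\Gamma_{FF}^{-1}y_F,
\]
which is $0$ if $F$ is empty. If $m_v$ is within $\delta_2/2$ of a multiple of $\pi$, we call $v$ \emph{aligned}, let $c_v$ be that multiple, and put $\delta(v)=\delta_2$. Otherwise we call $v$ \emph{damped} and put $c_v=m_v$ and $\delta(v)=\delta_1$. The terms of Lemma~\ref{lem:spin} are then of two kinds.
\begin{itemize}
\item In the first, $(u_v,y_v)=(1,c_v)$ and the weight is $\cos c_v$. We call $v$ plain.
\item In the second, $(u_v,y_v)=(w^{-2},c_v+t_v)$ and the weight is $\rho_{c_v}(t_v)\,dt_v$. We call $v$ near if $|t_v|\le\delta(v)$, and far otherwise.
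\end{itemize}
A complete sequence of choices is a \emph{history}. Let $W$ be the product of its weights. Then
\begin{equation}\label{eq:hist}
Z(J)=\int_{\text{histories}}dW\int_{\mathbb R^n}e^{x^TJx/2}\prod_v\gamma_{u_v,y_v}(dx_v).
\end{equation}
The lemma applies at each step because $\|P\|<w^{-2}$, so that the function required to be Schwartz is a finite sum of decaying Gaussians. For now the outer integral is an iterated one. Its absolute convergence is shown in the proof of Proposition~\ref{prop:rep}.

\subsection{Polymers}
Join two far vertices if their distance is at most $4$, and call the resulting components \emph{clusters}.

A \emph{large polymer} $X$ is a history whose far vertices form a single cluster $K_X$ and in which no aligned vertex is near. Its \emph{root} is $\min K_X$. Its \emph{territory} $T_X$ is the set of vertices within distance $2$ of $K_X$, so $|T_X|\le(\Delta^2+1)|K_X|$. Let $D_X\subseteq T_X\setminus K_X$ be the set of its damped vertices that are not far.

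A \emph{small polymer} with root $v$ is a history in which $v$ is near and all other vertices are plain. Its weight is $\rho_0(t_v)dt_v$, with $|t_v|\le\delta_2$.

For either kind of polymer, let $y_X$ be its vector $(y_v)$ and let $B_X=\{v:u_v=w^{-2}\}$. Two large polymers are \emph{compatible} if their territories are disjoint, and two small polymers if their roots differ. A small polymer is compatible with a large polymer $X$ if its root is not in $K_X\cup D_X$.

\begin{lemma}\label{lem:bij}
Histories correspond bijectively to sets of pairwise compatible polymers. Under this correspondence $W$ is the product of the weights of the polymers, $y=\sum y_X$, and $\{v:u_v=w^{-2}\}$ is the disjoint union of the sets $B_X$.
\end{lemma}

\begin{proof}
In any history, $\Gamma_{FF}$ is block diagonal with respect to the clusters, and a vertex $v$ is within distance $2$ of at most one cluster. So $m_v$ depends only on the far vertices of that cluster, and $m_v=0$ if there is no such cluster. Each cluster, together with the choices at the damped vertices around it, therefore defines a large polymer.

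It remains to choose between plain and near at the aligned vertices that are not far. These choices affect no prediction. Changing such a vertex from plain to near adds $t_v$ to $y_v$ and multiplies the weight by $\rho_0(t_v)dt_v$, because $\rho_{c_v}=(\cos c_v)\rho_0$. This is the same as adding a small polymer.
\end{proof}

Define the \emph{energy} of a large polymer $X$ with cluster $K$ by $\En_X:=y_K^T\Gamma_{KK}^{-1}y_K$. Taking successive Schur complements gives
\[
\En_X=\sum_{v\in K}\frac{(y_v-m_v)^2}{\Gamma'_v}\qquad\text{with }0<\Gamma'_v\le\Gamma_{vv}\le2w^{-2}.
\]
At a far vertex we have $|y_v-m_v|\ge|t_v|/2$ and $|t_v|>\delta_1$. Hence
\begin{equation}\label{eq:energy}
\En_X\ge\frac{w^2}8\sum_{v\in K}t_v^2\ge\frac{\ell^2|K|}8.
\end{equation}
By Cauchy--Schwarz, $m_v^2\le\Gamma_{vv}\En_X$. Also $(y_v-m_v)^2\le\Gamma_{vv}\En_X$ on $K$, and $|y_v-m_v|\le\delta_2$ elsewhere. It follows that $|y_v|\le\sqrt{\En_X}$ for all $v$.

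Let $\alpha_X$ be the vector that equals $10^{-3}\,\Gamma_{KK}^{-1}y_K$ on $K$ and vanishes elsewhere. Put
\begin{align*}
\chi_X&:=-y_X\cdot\alpha_X+\tfrac12\alpha_X^T(w^{-2}I-J)\alpha_X,\\
h_X&:=Q\alpha_X+i\big((w^{-2}I-P)\alpha_X-y_X\big).
\end{align*}
The vector $h_X$ is supported on $T_X$. We have $y_X\cdot\alpha_X=10^{-3}\En_X$ and
\[
w^{-2}\|\alpha_X\|^2+w^2\|Q\alpha_X\|^2=\alpha_X^T\Gamma\alpha_X=10^{-6}\En_X.
\]
Therefore
\begin{equation}\label{eq:h}
\begin{gathered}
\Re\chi_X\le-(10^{-3}-10^{-6})\En_X,\\
\|\Re h_X\|^2\le10^{-6}\En_X/w^2,\qquad\|h_X\|^2\le4|T_X|\En_X.
\end{gathered}
\end{equation}
For a small polymer put $\alpha_X=0$, $\chi_X=0$ and $h_X=-iy_X$. In this case $\|h_X\|\le\delta_2$.

\begin{prop}\label{prop:rep}
We have
\[
Z(J)=\int\prod_Xe^{\chi_X}dW(X)\int_{\mathbb R^n}e^{x^TJx/2}\prod_X\cosh(h_X\cdot x)\prod_v\gamma_{u_v,0}(dx_v).
\]
The outer integral is over sets of pairwise compatible polymers, and $u_v$ equals $w^{-2}$ on $\bigcup B_X$ and $1$ elsewhere.
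\end{prop}

\begin{proof}
Use Lemma~\ref{lem:bij} in \eqref{eq:hist}, and shift the contour by $x\mapsto x-i\sum_X\alpha_X$. For distinct compatible polymers $X,Y$ we have $\alpha_X\cdot\alpha_Y=\alpha_X^TJ\alpha_Y=y_Y\cdot\alpha_X=0$. Moreover $u_v=w^{-2}$ on the support of $\alpha_X$. So the inner integral becomes
\[
\int_{\mathbb R^n}e^{x^TJx/2}\prod_Xe^{\chi_X+h_X\cdot x}\prod_v\gamma_{u_v,0}(dx_v).
\]
We have $\operatorname{diag}(u)-P\succeq I/(2w^2)$, and the vectors $\Re h_X$ have disjoint supports. Up to a factor depending only on $n$ and $w$, this integral is thus bounded by $\prod_X\exp(\Re\chi_X+w^2\|\Re h_X\|^2)$. By \eqref{eq:energy} and \eqref{eq:h}, the outer integral in \eqref{eq:hist} converges absolutely.

Finally, negating all $t_v$ in one polymer $X$ negates its predictions, its centers and $h_X$. It preserves the weight, $\chi_X$, $B_X$ and compatibility. Averaging over these sign changes replaces $e^{h_X\cdot x}$ by $\cosh(h_X\cdot x)$.
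\end{proof}

\section{Zero-free regions}\label{sec:free}
In this section we prove Theorem~\ref{thm:multi}. By Lemma~\ref{lem:cosh}, each set of polymers in Proposition~\ref{prop:rep} contributes an average of Gaussian integrals. We interpolate holomorphically between the absence and the presence of each polymer, and then check the hypotheses of Lemma~\ref{lem:crit}.

\subsection{The holomorphic extension}
A \emph{selection} consists of one small and one large polymer with root $v$, for each $v\in V$. These polymers need not be compatible. For a large polymer put $N_X:=\exp(10^{-6}\En_X)$. By \eqref{eq:energy} we have $\Delta\le\exp\sqrt{8\En_X}$ and $|K_X|\le\En_X$, so \eqref{eq:h} gives
\begin{equation}\label{eq:N}
w^3\|h_X\|^2\le N_X.
\end{equation}
If $v\in T_X$ and $|K_X|=k$, then the root of $X$ is one of the at most $\Delta^{4k}$ vertices within distance $4k-2$ of $v$. Hence in every selection, for every $v$,
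\begin{equation}\label{eq:sum}
\sum_{X\text{ large},\ v\in T_X}\frac1{N_X}\le\sum_{k\ge1}\Delta^{4k}\exp(-10^{-7}k\ell^2)\le\Delta^{-3}.
\end{equation}

To each polymer we attach numbers $a_X,\theta_X\le1$, a domain $H_X$ and a function $\eta_X$ on $H_X$:
\[
\renewcommand{\arraystretch}{1.6}
\begin{array}{c|c|c}
&X\text{ small}&X\text{ large}\\ \hline
a_X&1&5000/\En_X\\
\theta_X&1/(200\ell^6)&N_X^{-2}\\
H_X&\{\Re\zeta>-1/(10w^2)\}&\{|\arg(\zeta+N_X^{-2})|<\pi/4\}\\
\eta_X(\zeta)&\frac{1-\zeta}{1+\zeta}&\frac{1-\zeta}{1+\zeta}\,e^{-N_X\zeta}
\end{array}
\]
Let $\lambda_X$ be the measure of Lemma~\ref{lem:cosh} for $a_X,\theta_X$, and let $S_X$ be the disk $|s-a_X|<(1+2\theta_X)a_X$. Note that $0\in S_X$, that $|s|\le4$ on $S_X$, and that $\eta_X(0)=1$ and $\eta_X(1)=0$. For large $X$ and $\zeta\in H_X$ we have
\begin{equation}\label{eq:sector}
\Re\zeta\ge|\zeta|/\sqrt2-2N_X^{-2}.
\end{equation}
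If $\Re\zeta>-\vartheta$ with $0<\vartheta\le1/3$, then $|1-\zeta|\le(1+3\vartheta)|1+\zeta|$. So on $H_X$,
\begin{equation}\label{eq:eta}
|\eta_X(\zeta)|\le
\begin{cases}
1+w^{-2}&\text{if $X$ is small},\\
\exp(5/N_X-N_X|\zeta|/2)&\text{if $X$ is large}.
\end{cases}
\end{equation}

Fix a selection, and a point $(\zeta_X,s_X)\in H_X\times S_X$ for each of its polymers. The point $(0,0)$ stands for the absence of $X$, and $\zeta_X=1$ for its presence. With $p=(1-1/(2w^2))^{-1}$, we now define
\[
u_v:=\frac1{2w^2}+\Big(p+(2w^2-p)\sum_{X:\,v\in B_X}\zeta_X\Big)^{-1}.
\]
This equals $1$ when the sum is $0$, and $w^{-2}$ when the sum is $1$. By \eqref{eq:sum} the expression in brackets has real part at least $1/2$, and at least $w^2$ if one of the $\zeta_X$ in it equals $1$. Hence
\begin{equation}\label{eq:u}
\Re u_v\ge\frac1{2w^2},\qquad\text{and}\qquad|u_v|\le\frac2{w^2}\ \text{ if $v\in B_X$ and $\zeta_X=1$}.
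\end{equation}

The real parts of the vectors $h_X$ must not accumulate where territories overlap. For large $X$ and $v\in T_X$ we therefore put
\[
g_{X,v}:=2\zeta_X\Big/\Big(1+\sum_{Y\text{ large},\ v\in T_Y}\zeta_Y\Big),\qquad k_{X,v}:=g_{X,v}\Re h_{X,v}+i\Im h_{X,v},
\]
and $k_{X,v}=0$ for $v\notin T_X$. For small $X$ put $k_X:=h_X$. By \eqref{eq:sum} and \eqref{eq:sector}, the denominator has real part at least $\frac23(1+\sum|\zeta_Y|)$. Therefore
\begin{equation}\label{eq:g}
|g_{X,v}|\le3|\zeta_X|,\qquad\sum_X|g_{X,v}|\le3,\qquad\|k_X\|\le4\|h_X\|.
\end{equation}
Finally, define the complex symmetric matrix
\[
U:=\operatorname{diag}(u)-J-\sum_Xs_Xk_Xk_X^T.
\]

\begin{lemma}\label{lem:pos}
We have $\Re U\succeq I/(4w^2)$, and hence $\|U^{-1}\|\le4w^2$. This remains true if the $u_v$ are replaced by any numbers of real part at least $1/(2w^2)$.
\end{lemma}

\begin{proof}
Let $x\in\mathbb R^n$ and apply \eqref{eq:sz} to $z=k_X\cdot x$. For a small polymer with root $v$ we have $\Re z=0$, so
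\[
\Re(s_Xz^2)\le2\theta_X\delta_2^2x_v^2=\frac{x_v^2}{100w^2}.
\]
For a large polymer, Cauchy--Schwarz with \eqref{eq:h} and \eqref{eq:N} gives
\[
\Re(s_Xz^2)\le\sum_{v\in T_X}\Big(\frac{|g_{X,v}|^2}{100w^2}+\frac1{N_X}\Big)x_v^2.
\]
Summing over $X$ and using \eqref{eq:sum} and \eqref{eq:g}, we find
\[
\Re(x^TUx)\ge\Big(\frac12-\frac1\ell-\frac1{100}-\frac9{100}-\frac{w^2}{\Delta^3}\Big)\frac{\|x\|^2}{w^2}\ge\frac{\|x\|^2}{4w^2}.
\]
Since $U$ is symmetric, $\Re U$ is its Hermitian part. This gives the bound on $U^{-1}$.
\end{proof}

We can now define, using principal square roots,
\[
\Psi:=\prod_v\sqrt{\frac{u_v}{2\pi}}\int_{\mathbb R^n}e^{-x^TUx/2}dx,\qquad\text{so that}\quad|\Psi|^2=\frac{\prod_v|u_v|}{|\det U|},
\]
and
\[
\Phi:=\Psi\cdot\prod_{\{X,Y\}\text{ incompatible}}\Big(1-\big(1-\eta_X(\zeta_X)\big)\big(1-\eta_Y(\zeta_Y)\big)\Big).
\]
The product is over pairs of distinct polymers in the selection. The function $\Phi$ is holomorphic in the variables $(\zeta_X,s_X)$, and it is nonzero when they all vanish. If $(\zeta_X,s_X)=(0,0)$, then $\Phi$ does not depend on which polymer $X$ of the given root and kind was selected.

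\subsection{Inserting a polymer}
The next estimate is uniform in all other polymers and their variables.

\begin{lemma}\label{lem:insert}
Changing $(\zeta_X,s_X)$ from $(0,0)$ to $(1,s)$, with $s\in S_X$, multiplies $|\Phi|$ by at most
\[
M(X):=
\begin{cases}
C\ell^3&\text{if $X$ is small},\\
7^{|B_X|}\,4^{|K_X|}\,(1+w^{-2})^{|D_X|}\,N_X&\text{if $X$ is large}.
\end{cases}
\]
\end{lemma}

\begin{proof}
We change $\Psi$ in three steps. Primes denote values after a step. Lemma~\ref{lem:pos} applies to every matrix that occurs.

First update $u_v$ for $v\in B_X$, one vertex at a time. By \eqref{eq:u}, each update multiplies $|\Psi|^2$ by
\[
\Big|\frac{u_v'}{u_v}\Big|\,\big|1+(u_v-u'_v)(U'^{-1})_{vv}\big|\le\Big|\frac{u_v'}{u_v}\Big|\big(1+4w^2|u_v|+4w^2|u'_v|\big)\le44.
\]
So this step multiplies $|\Psi|$ by at most $7^{|B_X|}$.

Next update the vectors $k_Y$. This is needed only if $X$ is large. Apart from $X$ itself, which still has $s_X=0$, it affects only large polymers $Y$ that are incompatible with $X$. By \eqref{eq:g}, the trace norm of $U-U'$ is at most
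\[
\sum_Y|s_Y|\big(\|k_Y\|+\|k'_Y\|\big)\|k_Y-k'_Y\|\le C\sum_Y\|h_Y\|^2|\zeta_Y|.
\]
For any matrix $A$, the number $\log|\det(I+A)|$ is at most the trace norm of $A$. Taking $A=U'^{-1}(U-U')$ and using \eqref{eq:N}, we see that this step multiplies $|\Psi|$ by at most $\exp(\sum_YN_Y|\zeta_Y|/2)$.

Last, change $s_X$ from $0$ to $s$. This multiplies $|\Psi|$ by
\[
|1+s\,k_X^TU'^{-1}k_X|^{1/2}\le\big(1+Cw^2\|h_X\|^2\big)^{1/2},
\]
which is at most $C\ell^3$ for small $X$ and at most $N_X$ for large $X$.

The product in the definition of $\Phi$ is multiplied by $\prod_Y\eta_Y(\zeta_Y)$, taken over all $Y$ incompatible with $X$. If $X$ is small, this has modulus at most $2$ by \eqref{eq:sum} and \eqref{eq:eta}.

Suppose that $X$ is large. Then the small $Y$ contribute at most $(1+w^{-2})^{|K_X|+|D_X|}$. By \eqref{eq:eta} the large $Y$ cancel the loss in the second step, up to a factor
\[
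\exp\Big(\sum_Y5/N_Y\Big)\le\exp(5|T_X|\Delta^{-3})\le2^{|K_X|}.
\]
Multiplying these bounds proves the lemma.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:multi}}
We apply Lemma~\ref{lem:crit} with one index $j$ for each root and each kind of polymer. A label is a pair $L=(X,s)$, where $X$ has that root and kind and $|s-a_X|=(1+\theta_X)a_X$. The measure is
\[
d\mu_j(L)=e^{\chi_X}\,dW(X)\,d\lambda_X(s).
\]

For each label, take the Riemann maps of $H_X$ and $S_X$, rotated and rescaled to give a holomorphic map $\mathbb D\to H_X\times S_X$ with $0\mapsto(0,0)$ and $r(L)\mapsto(1,s)$. Here $\log\frac{1+r(L)}{1-r(L)}$ is the larger of the two hyperbolic distances involved. The distance from $0$ to $s$ in $S_X$ is at most $\log(25/\theta_X^2)$, as one sees by passing through the center. The distance from $0$ to $1$ in $H_X$ is $\log(1+10w^2)$ for small $X$ and $2\log(1+N_X^2)$ for large $X$. Thus
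\begin{equation}\label{eq:r}
\frac1{1-r(L)}\le
\begin{cases}
11w^2&\text{if $X$ is small},\\
25N_X^4&\text{if $X$ is large}.
\end{cases}
\end{equation}
Composed with these maps, $\Phi$ is admissible in each variable and nonzero at the origin. It satisfies \eqref{eq:ratio} by Lemma~\ref{lem:insert}.

We check \eqref{eq:small}. For small polymers, \eqref{eq:rho} gives $\int_{|t|\le\delta_2}|\rho_0|\le Cw\delta_2^5=C\ell^{15}w^{-4}$, and $\lambda_X$ has total variation at most $C\ell^6$. So the integral in \eqref{eq:small} is at most
\[
C\ell^{15}w^{-4}\cdot\ell^6\cdot\ell^3\cdot w^2=C\ell^{-2}\le\tfrac14.
\]

For large polymers, first fix the cluster $K$ and the numbers $(t_v)_{v\in K}$. These determine all centers $c_v$, the set $D_X$, and $\En_X$. At $v\in D_X$ we have $|\sin c_v|\ge\delta_2/4=\ell^3/(4w)$, so \eqref{eq:rho} gives
\[
\int_{|t|\le\delta_1}|\rho_{c_v}|\le Cw\delta_1^2|\sin c_v|\le\frac C\ell\sin^2c_v.
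\]
Including its share of $M(X)$, the choice between plain and near at $v$ therefore contributes at most
\[
(1+w^{-2})\Big(|\cos c_v|+\frac{7C}\ell\sin^2c_v\Big)\le(1+w^{-2})\Big(1-\frac14\sin^2c_v\Big)\le1.
\]
The aligned vertices outside $K$ have weights of modulus $1$. The factors that depend on $\En_X$ come from $e^{\chi_X}$, $\lambda_X$, $M(X)$ and \eqref{eq:r}. Their product is at most
\[
e^{-(10^{-3}-10^{-6})\En_X}\cdot2N_X^2e^{10^{-4}\En_X}\cdot N_X\cdot25N_X^4\le50\,e^{-8\cdot10^{-4}\En_X}.
\]
By \eqref{eq:energy}, each vertex of $K$ then contributes at most
\[
Cw\int_{|t|>\delta_1}e^{-10^{-4}w^2t^2}dt\le Ce^{-10^{-4}\ell^2}.
\]
There are at most $(e\Delta^4)^k$ clusters of size $k$ with a given root. So the integral in \eqref{eq:small} is at most
\[
50\sum_{k\ge1}\big(C\Delta^4e^{-10^{-4}\ell^2}\big)^k\le\tfrac14.
\]
Lemma~\ref{lem:crit} now shows that $I_{2n}\cdots I_1\Phi\ne0$.

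It remains to identify this number. It is an absolutely convergent integral over sets of polymers with $\zeta_X=1$, all other variables being zero. If two of these polymers are incompatible, then $\Phi=0$. Otherwise $\Phi=\Psi$, we have $k_X=h_X$ for each of them, and $u_v$ equals $w^{-2}$ on $\bigcup B_X$ and $1$ elsewhere. Integrating over the $s_X$, which is justified by Lemma~\ref{lem:pos}, turns each factor $e^{s_X(h_X\cdot x)^2/2}$ into $\cosh(h_X\cdot x)$. By Proposition~\ref{prop:rep} we conclude that $Z(J)=I_{2n}\cdots I_1\Phi\ne0$. This proves Theorem~\ref{thm:multi}, and with it Theorem A.\qed

\section{Zeros and hardness}\label{sec:hard}
In this section we prove Theorem B. Asymptotic notation refers to $\Delta\to\infty$.

\subsection{Proof of part (i)}
Let $N=\lceil\sqrt{\Delta/\log\Delta}\,\rceil$ and $k=\lfloor(\Delta-1)/2\rfloor$. Start with $N$ disjoint edges $u_iv_i$. For each $i<N$, give $u_i$ and $u_{i+1}$ a set of $k$ new common neighbors, and do the same for $v_i$ and $v_{i+1}$. The resulting graph $G$ lies in $\mathcal G_\Delta$.

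Averaging over the common neighbors of a pair gives the factor $q=\cosh^k(2\beta)$ if its two spins agree, and $1$ otherwise. On the disk $|N\beta-i\pi/2|\le1/\Delta$ we have
\[
|q|=\exp\big(-(\pi^2/4+o(1))\log\Delta\big)\le\Delta^{-2}.
\]
Separating the four configurations in which both sequences $(\sigma_{u_i})$ and $(\sigma_{v_i})$ alternate, we obtain
\[
4^NZ_G(\beta)=4\cosh(N\beta)+O\big((1+|q|)^{2N}-1\big)=4\cosh(N\beta)+o(1/\Delta).
\]
On the boundary of the disk, $|\cosh(N\beta)|\ge1/(2\Delta)$. By Rouch\'e's theorem $Z_G$ has a zero in the disk. It satisfies $|\Re\beta|\le1/(N\Delta)$ and $|\Im\beta|\le2/N$, as required.\qed

\subsection{Proof of part (ii)}
By (H) we may assume that $|\tanh\beta|\le1/\sqrt{\Delta-1}$. Then $|\beta|<2/\sqrt\Delta$, and so $|\Re\beta|\ge20(\log\Delta)/\Delta$.

Let $k=\lfloor\Delta/3\rfloor-1$, and let $u,v$ be two vertices on the same side of $K_{k,k}$. Let $b'$ be the ratio of the total weight of the configurations with $\sigma_u\ne\sigma_v$ to that of the configurations with $\sigma_u=\sigma_v$. Flipping all spins on the other side shows that $b'$ is an even function of $\beta$. To estimate it we may therefore assume that $\Re\beta>0$, so that $|b|^k\le\Delta^{-13}$.

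Every cut of $K_{k,k}$ has a side $U$ of size $j\le k$. If $j=1$, then $|\delta(U)|=k$. If $j\ge2$, then $|\delta(U)|\ge jk-j^2/2\ge k+jk/4$. The cuts with $j\ge2$ thus have total weight at most
\[
|b|^k\sum_{j\ge2}(2k)^j\Delta^{-13j/4}=o(|b|^k).
\]
So the cuts separating $u$ from $v$ have weight $(2+o(1))b^k$, and the others have weight $1+o(1)$. Hence, for either sign of $\Re\beta$, the number $b'$ is well defined, algebraic, nonzero and $o(1)$.

Adding the edge $uv$ changes $b'$ to $bb'$, which is also $o(1)$. As $b$ is not real, one of the two gadgets has a non-real ratio $b''$. It satisfies $b''\neq\pm i$ and $|b''-1|/|b''+1|>1/\sqrt2$.

Given $H\in\mathcal G_3$, replace each edge by this gadget, with $u$ and $v$ as its endpoints. The resulting graph lies in $\mathcal G_\Delta$. Its partition function equals $\sum_{U\subseteq V(H)}(b'')^{|\delta(U)|}$, up to a nonzero factor that is easy to compute. The statement now follows from (H) with maximum degree $3$.\qed

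\end{document}
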